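# Positive entropy forces Cox statistics and long hitting times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a $C^{1+\alpha}$ map of a compact manifold and let $\mu$ be any ergodic measure of positive entropy. We prove that, for most centres and most scales, the rescaled process of visits to a small ball is close to a Cox process, that is, a Poisson process with random intensity. No mixing, hyperbolicity or Markov structure is assumed. It follows that, almost everywhere,
$$\limsup_{r\to0}\tau_{B(y,r)}(x)\,\mu(B(y,r))=\infty,\qquad \liminf_{r\to0}\tau_{B(x,r)}(x)\,\mu(B(x,r))=0.$$
Under a qualitative product-structure condition the process is asymptotically Poisson. This applies to every ergodic SRB measure of positive entropy on an orientable surface.

## 1. Introduction

### 1.1 The problem and earlier results

Write $\tau_B(x)=\min\{j\ge1:T^jx\in B\}$, and put
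$$E_r(x,y)=\tau_{B(y,r)}(x)\,\mu(B(y,r)),\qquad R_r(x)=E_r(x,x).$$

Pawelec and Urbański [PU] raised the problem of the upper limits of $E_r$ and $R_r$. They proved that $\limsup E_r=\infty$ almost everywhere for Gibbs measures of expanding maps and graph directed Markov systems. By inducing, they extended this to certain equilibrium states of tame topological Collet–Eckmann maps and meromorphic maps. We ask what really causes this behaviour, and which laws of visits to small balls a chaotic smooth system can have.

The strongest earlier results we know are of three kinds.

* **Systems with strong statistical structure.** Holland, Kirsebom, Kunde and Persson [HKKP] found sharp series criteria for long hitting times for exponentially mixing interval maps. Poisson laws for balls are known under quantitative mixing or tower assumptions on the map or an induced map [CC, HW, PS1, PS2, BS].
* **Symbolic processes.** Downarowicz and Lacroix [DL] proved the *law of series*. In an ergodic finite-state process of positive entropy, most long cylinders $B$ satisfy $\mu\{\tau_B\,\mu(B)>t\}\ge e^{-t}-o(1)$.
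* **General recurrence.** Boshernitzan [B] proved that $\liminf n^{1/\beta}\operatorname{dist}(T^nx,x)<\infty$ almost everywhere if the space has $\sigma$-finite $\beta$-dimensional Hausdorff measure. Faster recurrence is known under mixing assumptions; see [P].

We show that for smooth maps, positive entropy alone suffices for long hitting times, and that it determines the form of the whole process of visits.

### 1.2 Results

Let $X\subset\mathbb R^d$ be a bounded Borel set. Balls are taken in $X$, for a metric $\varrho$ bi-Lipschitz equivalent to the Euclidean one. Let $T:X\to X$ be a Borel map preserving an ergodic probability $\mu$. We assume the following regularity.

**(S)** There are $\alpha\in(0,1]$, a measurable matrix function $A$, and a function $C\ge1$ with $\log C\in L^1(\mu)$, such that for almost every $x$ and all $z\in X$,
$$\|A(x)\|\le C(x),\qquad |Tz-Tx-A(x)(z-x)|\le C(x)|z-x|^{1+\alpha}.$$

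After embedding in $\mathbb R^d$, every $C^{1+\alpha}$ map of a compact Riemannian manifold satisfies (S) with constant $C$. Non-invertibility, critical points and zero Lyapunov exponents are allowed. So are singularities of polynomial type, provided the logarithm of the distance to them is integrable.

For $B=B(y,r)$ put $\mu_B=\mu(\cdot\mid B)$. The *visit process* is the set of points $(j\mu(B),T^jx)$ with $j\ge1$ and $T^jx\in B$, where $x$ has law $\mu$. Its law is determined by
$$G_{y,r}(f)=\int\prod_{j\ge1}\bigl(1-f(j\mu(B),T^jx)\,\mathbf 1_B(T^jx)\bigr)\,d\mu(x).$$
For a Cox process with random intensity measure $\Lambda$, the corresponding functional is $\mathbb E e^{-\Lambda(f)}$.

For $t\ge1$ we test against all $f:[0,\infty)\times X\to[0,1]$ that vanish at times $s\ge t$ and satisfy
$$|f(s,x)-f(s',x')|\le t\bigl(|s-s'|+\varrho(x,x')/r\bigr).$$
Define
$$\mathrm{Cox}_t(y,r)=\inf_\Lambda\sup_f\bigl|G_{y,r}(f)-\mathbb Ee^{-\Lambda(f)}\bigr|,$$
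where $\Lambda$ ranges over random measures with $\mathbb E\Lambda\le \mathrm{Leb}\otimes\mu_B$. Let $\mathrm{Poi}_t(y,r)$ be the same supremum for the deterministic choice $\Lambda=\mathrm{Leb}\otimes\mu_B$.

For $g\ge0$, the mean over centres and scales is
$$\langle g\rangle=\limsup_{N\to\infty}\frac1N\int_0^N\!\!\int g(y,2^{-u})\,d\mu(y)\,du .$$
If $g$ is not measurable, take the infimum over measurable majorants. For bounded $g$, the equality $\langle g\rangle=0$ means that $g(\cdot,r)\to0$ in probability along a set of radii of logarithmic density one.

**Theorem A.** *Assume (S) and $h_\mu(T)>0$. Then $\langle\mathrm{Cox}_t\rangle=0$ for every $t$.*

**Theorem B.** *Assume (S) and $h_\mu(T)>0$. Then:*

1. *$\bigl\langle(e^{-t}-\mu\{x:E_r(x,y)>t\})^+\bigr\rangle=0$ for every $t>0$;*
2. *$\limsup_{r\to0}E_r(x,y)=\infty$ for $\mu\times\mu$-almost every $(x,y)$;*
3. *$\liminf_{r\to0}R_r(x)=0$ for $\mu$-almost every $x$.*

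Part 1 is the law of series for balls. Part 2 replaces the tameness, Collet–Eckmann and equilibrium hypotheses in the interval and rational theorems of [PU] by positive entropy, and it holds in every dimension. Part 3 implies that
$$\liminf_{n\to\infty} n^{1/\beta}\varrho(T^nx,x)=0$$
for almost every $x$ with $\liminf_{r\to0} r^{-\beta}\mu(B(x,r))>0$. Thus Boshernitzan's constant vanishes for every absolutely continuous ergodic measure of positive entropy.

The intensity is deterministic under the following condition, which involves no rate of mixing.

**(P)** The system is a factor, by a map $\pi$, of an ergodic stationary process $(\zeta_j)_{j\in\mathbb Z}$ on a countable alphabet. The map $\pi$ is Hölder: for some $c>0$, sequences agreeing on $[-w,w]$ have images at distance $O(2^{-cw})$. The joint law of $(\zeta_j)_{j<0}$ and $(\zeta_j)_{j\ge0}$ is absolutely continuous with respect to the product of their laws.

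**Theorem C.** *Assume (S), (P) and $h_\mu(T)>0$. Then $\langle\mathrm{Poi}_t\rangle=0$ for every $t$. Moreover, both $E_r$ and $R_r$ have lower limit $0$ and upper limit $\infty$ almost everywhere.*

For example, take a $C^{1+\alpha}$ diffeomorphism of a compact orientable surface. Let $\mu$ be an ergodic measure of positive entropy that is either SRB or an equilibrium state of a Hölder potential. Sarig [S, §§3–5] shows that $\mu$ is a Hölder image of an equilibrium measure $\nu$ on a countable Markov shift. Such a measure satisfies $\nu[uv]\le c\,\nu[u]\nu[v]$, with $c$ depending only on the last letter of $u$. This gives (P). For hyperbolic equilibrium states in higher dimension, see [ALP, §8].

Our theorems give no rates, concern almost every centre, and allow exceptional radii of logarithmic density zero. In their narrower settings, several of the results cited above are stronger in these respects.

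### 1.3 Sharpness

*Positive entropy cannot be dropped.* For the golden rotation, $E_r$ is bounded above and $R_r$ is bounded away from zero.

*"Cox" cannot be replaced by "Poisson".* Take Lebesgue measure for the product of the doubling map and a rotation whose continued fraction denominators satisfy $\log q_{k+1}/\log q_k\to\infty$. Let $q_{k+1}^{-1/4}\le r\le q_k^{-2}$. For time $O(r^{-2})$, a rotation orbit stays within $O(r^2)$ of a $q_k$-periodic orbit. Hence $\mu\{E_r\le t\}=O_t(q_kr)\to0$. These radii have upper logarithmic density one.

*Some link between the metric and the dynamics is necessary.* Take any aperiodic ergodic automorphism and build refining finite partitions as follows. At step $k$, first refine by the $k$-th set of a separating sequence. Then cut each atom $Y$ into the levels of a tower for the induced map with heights $m$ and $m+1$, merging the top two levels. Each new atom has measure at most $2\mu(Y)/m$ and is met in any $m+1$ consecutive visits to $Y$. For large $m$, outside a set of measure $2^{-k}$, every $Y$ is visited $m+1$ times before time $2m/\mu(Y)$. So $\limsup E_r\le4$ for the ultrametric whose balls are these atoms.

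### 1.4 Method

The idea that a rare event is a random thinning of a less rare one comes from [DL]. For cylinders, this thinning is performed by the last few symbols of one fixed process. For balls, the process changes with the radius, so we need two estimates that are uniform across scales.

* Fine itineraries carry little long-range information (Proposition 6).
* A bounded number of final digits of the position is unpredictable from the earlier itinerary (Proposition 7).

The second estimate is the main step. Section 5 combines the two.

## 2. Preliminaries

Logarithms are to base $2$, and $h=h_\mu(T)>0$. Discarding a null set, rescaling and enlarging $C$, we may assume that $X$ has Euclidean diameter at most $1$, that $C$ is integer valued, that (S) holds for all $x$, and that
$$|Tz-Tx|\le C(x)|z-x|.\tag{1}$$

Let $(\Omega,\sigma,\mathbb P)$ be the natural extension, with points $\omega=(x_j)_{j\in\mathbb Z}$. A subscript $j$ on a function denotes its value at time $j$; for example, $C_j=C(x_j)$. A function $K\ge1$ is *tempered* if $\log K_j=o(|j|)$ almost surely. The function $C$ is tempered. We work on an invariant set of full measure on which the almost sure statements below hold.

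**Lemma 1.** *For every finite measure $\rho$ on $X$, every $r>0$ and every $\lambda>1$,*
$$\int\frac{\rho(B(y,r))}{\mu(B(y,r))}\,d\mu(y)=O(\rho(X)),\qquad \Bigl\langle\log\frac{\mu(B(y,\lambda r))}{\mu(B(y,r))}\Bigr\rangle\le d\log\lambda .$$

*Proof.* The integral of $1/\mu(B(y,r))$ over a set of diameter less than $r$ is at most $1$. Each ball of radius $r$ is covered by $O(1)$ such sets, so Fubini's theorem gives the first bound.

For $r\le1$, the space $X$ is covered by $O(r^{-d})$ such sets. By Jensen's inequality, the nonnegative nondecreasing function $\varphi(u)=-\int\log\mu(B(y,2^{-u}))\,d\mu(y)$ is at most $du+O(1)$ for $u\ge0$. Finally,
$$\int_0^N(\varphi(u)-\varphi(u-\log\lambda))\,du\le\varphi(N)\log\lambda.\qquad∎$$

### Grids

Translate the dyadic grid by a uniform random vector in $[0,1]^d$. Cubes of level $n$ have side $2^{-n}$. Let $Z^n_j$ be the level-$n$ cube containing $x_j$, and let $\operatorname{Av}$ denote the average over the translation. Probabilities and entropies involving $Z^n$ are computed with the translation fixed. For every point $x$,
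$$\operatorname{Av}\mathbf 1\{x\text{ is within }\lambda2^{-n}\text{ of a level-}n\text{ boundary}\}\le2d\lambda.\tag{2}$$

We also fix one translate, with cubes $D^m(x)$ and level-$m$ boundaries $\partial_m$, such that
$$\mu\{\operatorname{dist}(x,\partial_m)\le2^{-m-k}\}\le \mathrm{const}\,(m+1)^2(k+1)^2\,2^{-k}\qquad(m,k\ge0).\tag{3}$$
Almost every translate works, by (2) and summation over $m,k$. Note that $H(D^m)\le d(m+1)$.

**Lemma 2.** *For each $n$ and each translation, there is a positive integer valued function $U=O(C^d)$ such that $Z^n_{j+1}$ is a function of $(Z^n_j,U_j)$. In particular $h<\infty$.*

*Proof.* For a cube $z$, order the cubes meeting $T(z\cap X)$ by the least value of $C$ at a point of $z$ mapped into them. For $x\in z$, let $U(x)$ be the rank of the cube containing $Tx$. By (1), $T(z\cap\{C\le c\})$ meets $O(c^d)$ cubes, so $U=O(C^d)$.

Since $\sum k^{-2}\le2$, every positive integer valued variable satisfies $H(U)\le1+2\mathbb E\log U$. Thus the entropy rates $h(Z^n)$ are bounded, and they increase to $h$. ∎

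Fix a level $\mathcal Q$ of the fixed grid with $h(\mathcal Q)\ge h/2$. The next argument is familiar; compare [STV].

**Lemma 3.** *For almost every $x$, the Euclidean ball of radius $2^{-n/3}$ about $x$ has measure $o(n^{-2})$, and for large $n$ it contains none of $Tx,\dots,T^{n^2}x$.*

*Proof.* By (3) and Borel–Cantelli, $\operatorname{dist}(T^jx,\partial\mathcal Q)\ge c(x)2^{-j}$ for all $j\ge0$, with $c(x)>0$. By (1) and the ergodic theorem, there is $c'>0$ such that the ball eventually lies in the $\mathcal Q$-cylinder of $x$ of length $\lfloor c'n\rfloor$.

The cylinder of length $m$ has measure $2^{-mh(\mathcal Q)+o(m)}$ by the Shannon–McMillan–Breiman theorem. The return time of $x$ to it is $2^{mh(\mathcal Q)+o(m)}$ by the Ornstein–Weiss theorem [OW]. ∎

### Lyapunov norms

We use the multiplicative ergodic theorem for possibly singular matrices over an invertible base [FLQ], with its tempered estimates [DF], in the following standard form.

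**Fact 4.** *Suppose $[a,b]$ contains no Lyapunov exponent of $A$. There is a measurable splitting $\mathbb R^d=E^-\oplus E^+$ over $\Omega$ such that $A_jE_j^-\subset E^-_{j+1}$ and $A_j:E_j^+\to E^+_{j+1}$ is bijective. There are measurable norms $\|v\|_j=\max(\|v^-\|_j,\|v^+\|_j)$ and a tempered function $K$, with $K_{j+1}\le2K_j$, such that*
$$|v|\le\|v\|_j\le K_j|v|,\qquad \|A_jv^-\|_{j+1}\le2^a\|v^-\|_j,\qquad\|A_jv^+\|_{j+1}\ge2^b\|v^+\|_j .$$

For two orbits $\omega,\omega'$, write
$$v_j=x_j'-x_j,\qquad e_j=v_{j+1}-A_jv_j,$$
so that $|e_j|\le C_j|v_j|^{1+\alpha}$. Matrices, norms and constants always belong to $\omega$. The next lemma uses Mañé's partition [M].

**Lemma 5.** *Suppose $\gamma>0$ and $[\gamma/2,5\gamma]$ contains no exponent, and apply Fact 4 to this interval. There are a set $\Omega_*$ of positive measure and a countable partition $\xi$ of $\Omega$, of finite entropy and refining $\mathcal Q$, with the following property. If $\sigma^{p_0}\omega\in\Omega_*$ and $\xi_i(\omega')=\xi_i(\omega)$ for $p_0\le i<q$, then for $p_0\le p\le j\le q$,*
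$$|v_j|\le\max\bigl\{2^{\gamma(j-p)}K_p|v_p|,\ 2^{-4\gamma(q-j)}K_q|v_q|\bigr\}.\tag{4}$$

*Proof.* Choose $\kappa>0$ with $2^{\gamma/2}+\kappa\le2^\gamma$ and $2^{5\gamma}-\kappa\ge2^{4\gamma}$. Choose $K_*$ so that $\Omega_*=\{K\le K_*\}$ has positive measure. On $\Omega_*$, let $\tau$ be the return time, let $\Pi=C_0\cdots C_{\tau-1}$, and let $b\ge1$ be the least integer with
$$2^\tau K_*\Pi\,(\Pi\sqrt d\,2^{-b})^\alpha\le\kappa .$$
Put $b=0$ elsewhere. Kac's formula shows that $b$ is integrable. Hence $\xi=(b,D^b(x_0),\mathcal Q(x_0))$ has finite entropy.

Apply (1) between consecutive visits to $\Omega_*$. Agreement of the $\xi$-names then gives $\|e_j\|_{j+1}\le\kappa\|v_j\|_j$ for $p_0\le j<q$.

Call $j$ *unstable* if $\|v_j^+\|_j\ge\|v_j^-\|_j$. We always have $\|v^-_{j+1}\|_{j+1}\le2^\gamma\|v_j\|_j$. If $j$ is unstable, then $\|v^+_{j+1}\|_{j+1}\ge2^{4\gamma}\|v_j\|_j$, and so $j+1$ is unstable too. Thus an unstable $j$ satisfies the second bound in (4). If $j$ is not unstable, then neither is any earlier time, and the first bound holds. ∎

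## 3. Fine itineraries carry little long-range information

From now on $\ell=n^2$. Put
$$\delta_n=\frac1\ell H(Z_0^n,\dots,Z^n_{\ell-1})-h(Z^n)\ \ge0 .$$

**Proposition 6.** $\operatorname{Av}\delta_n\to0$.

*Proof.* Take a small $\gamma$ and the partition $\xi$ of Lemma 5. Let $b=\lceil4\gamma\ell\rceil$. Let $W$ consist of $D^b(x_0)$, $D^b(x_\ell)$ and the $\xi_i$ with $-\gamma\ell\le i<\ell$. Consider the conditions:

* the orbit visits $\Omega_*$ during $[-\gamma\ell,0]$;
* $\sqrt d\max(K_0,K_\ell)\le2^{\gamma\ell}$;
* each of $x_0,\dots,x_{\ell-1}$ is farther than $2^{-2\gamma\ell}$ from the level-$n$ boundaries of the random grid.

Let $\Omega'$ be the event that one of them fails. By ergodicity, stationarity and (2), $\operatorname{Av}\mathbb P(\Omega')\to0$.

If $\omega\notin\Omega'$ and $W(\omega')=W(\omega)$, then (4) gives $|v_j|\le2^{-2\gamma\ell}$ for $0\le j\le\ell$. So $W$ determines the itinerary outside $\Omega'$. Using Lemma 2 on $\Omega'$, we get
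$$H(Z^n_0,\dots,Z^n_{\ell-1})\le H(W)+1+d(n+1)+\sum_{j<\ell}\mathbb E\bigl[\mathbf 1_{\Omega'}(1+2\log U_j)\bigr].$$
The average of the last sum is $o(\ell)$, because $\log C$ is integrable. Also $H(W)\le((1+\gamma)h+8d\gamma+o(1))\ell$. Finally, $h(Z^n)\uparrow h<\infty$ for every translation. Let $\gamma\to0$. ∎

## 4. The last digits are unpredictable

For $n\ge k\ge1$ and $m\ge0$, let
$$\Gamma_m=\bigl(Z_0^{n-k};\ Z^n_{-s},\ k\le s\le m\bigr).$$
This records the present without its last $k$ digits, and a finite past without its last $k$ steps. Write $\mathbb P(Z\mid\Gamma)$ for the conditional probability of the value that $Z$ actually takes. Define
$$\pi_n(\varepsilon,k)=\sup_m\mathbb P\bigl\{\mathbb P(Z_0^n\mid\Gamma_m)>\varepsilon\bigr\}.$$

**Proposition 7.** *For each $\varepsilon\in(0,1)$ there is $k$ such that*
$$\limsup_{N\to\infty}\frac1N\sum_{n=k}^N\operatorname{Av}\pi_n(\varepsilon,k)\le4\varepsilon .$$

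It is essential that $k$ does not depend on $n$. Lyapunov exponents locate scales only up to an error $o(n)$, which is too crude. We obtain bounded errors by linearizing conditional measures on unstable sets.

### 4.1 A filtration

Fix $\gamma<h/(40d)$ as in Lemma 5, together with $\xi$, $E^\pm$ and $K$. Let $\mathcal F_j$ be generated by
$$\xi_i\quad\text{and}\quad D^{\lfloor2\gamma(j-i)\rfloor}(x_i),\qquad i\le j .$$
These $\sigma$-algebras are shifts of one another, and they increase to the Borel $\sigma$-algebra. Let $\mathbb P_j^\omega$ be the conditional measures. Each is carried by the $\mathcal F_j$-atom of $\omega$.

If $\omega'$ lies in that atom, then $|v_p|=O(2^{-2\gamma(j-p)})$. Letting $p\to-\infty$ in (4) gives
$$|v_{q-s}|\le K_q2^{-4\gamma s}|v_q|\qquad(q\le j,\ s\ge0).\tag{5}$$

Part (b) of the next lemma is a weak form of the principle that unstable manifolds carry the entropy [LY]. We prove it directly under (S).

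**Lemma 8.** *(a) $\mathbb P_1^\omega\ll\mathbb P_0^\omega$ almost surely. (b) With positive probability, $\mathbb P_0^\omega$ is not a point mass.*

*Proof.* By (3) and Borel–Cantelli, there is an almost surely finite $s_0(\omega)$ such that
$$\operatorname{dist}(x_{-s},\partial_{\lfloor2\gamma(s+1)\rfloor})>2^{-3\gamma s}\qquad(s\ge s_0).\tag{6}$$

(a) By (5) and (6), all but finitely many generators of $\mathcal F_1$ are constant on the $\mathcal F_0$-atom of $\omega$. That atom is therefore a countable union of $\mathcal F_1$-atoms, which proves (a).

(b) For large $S$, put $b=\lceil7\gamma S\rceil$. Then
$$H\bigl(\xi_1,\dots,\xi_S\mid\xi_{\le0},D^b(x_{-S})\bigr)\ge Sh/2-d(b+1)\ge Sh/4 .$$
By the chain rule and stationarity, there is $S'\in[S,2S)$ with
$$H(\xi_1\mid\mathcal G_S)\ge h/4,\tag{7}$$
where $\mathcal G_S$ is generated by $\xi_{\le0}$ and $D^b(x_{-S'})$.

Fix $k$ and let $Y_S=(D^{\lfloor2\gamma s\rfloor}(x_{-s}))_{k\le s\le S}$. Consider the event
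$$K_0\le2^{\gamma k},\qquad s_0\le k,\qquad\sqrt d\,K_{-S'}\le2^{\gamma S}.$$
Its probability is arbitrarily close to $1$ if $k$, and then $S$, are large. If $\omega$ is in this event and $\omega'$ is in its $\mathcal G_S$-atom, then (4) with $p=-S'$ and $q=0$ gives $|v_{-s}|\le2^{-3\gamma s}$ for $k\le s\le S$. By (6), $\mathcal G_S$ determines $Y_S$ on this event.

Suppose (b) fails. Then $\mathcal F_{-k}$ is the full $\sigma$-algebra modulo null sets. By martingale convergence, $(\xi_{\le0},Y_S)$ predicts $\xi_1$ with error probability tending to $0$ as $S\to\infty$. Hence $\mathcal G_S$ predicts $\xi_1$ with arbitrarily small error probability. Since $H(\xi)<\infty$, this makes $H(\xi_1\mid\mathcal G_S)$ arbitrarily small, contradicting (7). ∎

### 4.2 Linearization

**Lemma 9.** *There are measurable subspaces $V(\omega)\ne\{0\}$ such that $A_0:V(\omega)\to V(\sigma\omega)$ is bijective, and functions $\Phi(\omega,\omega')\in V(\omega)$ and $\Theta(\omega,\omega')<\infty$, defined for $\mathbb P_0^\omega$-almost every $\omega'$, with the following properties. Let $L_j:V(\sigma^j\omega)\to V(\omega)$ be the inverse of $A_{j-1}\cdots A_0$, and let $\Delta_j$ be its Euclidean norm. Almost surely:*

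*(a) The law of $\Phi(\omega,\cdot)$ under $\mathbb P_0^\omega$ is not carried by a proper subspace of $V(\omega)$.*

*(b) $\Delta_j\le C_j\Delta_{j+1}$ and $\Delta_j\le K_j2^{-5\gamma j}$.*

*(c) There are numbers $o_j(\omega)\to0$ such that, for $\mathbb P_j^\omega$-almost every $\omega'$,*
$$\bigl|x_0'-x_0-L_j\Phi(\sigma^j\omega,\sigma^j\omega')\bigr|\le o_j(\omega)\,\Delta_j\,\Theta(\sigma^j\omega,\sigma^j\omega').$$

*Proof.* Give pairs the law $\mathbb P(d\omega)\mathbb P_0^\omega(d\omega')$. Consider the decay rate
$$\liminf_{s\to\infty}\bigl(-s^{-1}\log|v_{-s}|\bigr).$$
It is at least $4\gamma$ by (5), and it is finite when $\omega'\ne\omega$ by (1). By Lemma 8(b), its essential infimum $\chi$ is finite.

Choose $\chi<a<a'<b<(1+\alpha)\chi$ so that $[a,b]$ contains no exponent. Apply Fact 4 to $[a,b]$, obtaining a splitting $F^\pm$, norms $\|\cdot\|'$ and a function $K'$. In this proof, the superscripts $\pm$ on vectors refer to $F^\pm$, and implied constants may depend on the pair.

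Since $b<(1+\alpha)\chi$ and $C,K'$ are tempered, $\|e_{-s}\|'_{1-s}=O(2^{-bs})$. Iterating
$$\|v^+_{-s}\|'_{-s}\le2^{-b}\bigl(\|v^+_{1-s}\|'_{1-s}+\|e_{-s}\|'_{1-s}\bigr)$$
gives $|v^+_{-s}|=O(s2^{-bs})$. Since $a<b$, we can define
$$u_j=v_j^--\sum_{i<j}A_{j-1}\cdots A_{i+1}e_i^-\ \in F_j^- ,$$
and for $j=-s$ the sum is $O(2^{-bs})$. Then $u_{j+1}=A_ju_j$, and
$$\Theta:=\sup_{s\ge0}2^{a's}|v_{-s}-u_{-s}|<\infty .$$

Put $\Phi=u_0$. The formula for $u_j$ shows that $\Phi(\sigma\omega,\sigma\omega')=A_0\Phi(\omega,\omega')$.

We have $|u_{-s}|=O(2^{-4\gamma s})$. The $E^-$-component of $u_j$ has size at most $2^{\gamma s/2}K_{j-s}|u_{j-s}|$, which tends to $0$ as $s\to\infty$. So $u_j\in E_j^+$, where the cocycle is injective. If $\Phi=0$, then all $u_j$ vanish and the decay rate is at least $a'>\chi$. Hence $\Phi\ne0$ with positive probability.

Let $V(\omega)\subset E^+\cap F^-$ be the span of the support of the law of $\Phi(\omega,\cdot)$. This gives (a). By Lemma 8(a) and the equivariance of $\Phi$, we have $V(\sigma\omega)\subset A_0V(\omega)$. Ergodicity makes $\dim V$ constant. So this inclusion is an equality, and $\dim V\ge1$.

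The identity $L_j=L_{j+1}A_j$ and the inclusion $V\subset E^+$ give (b). The inclusion $V\subset F^-$ gives $\Delta_j\ge2^{-aj}/K'_0$. The left side of (c) is at most $2^{-a'j}\Theta(\sigma^j\omega,\sigma^j\omega')$. So (c) holds with $o_j=K_0'2^{-(a'-a)j}$. ∎

### 4.3 Proof of Proposition 7

Put $p=\varepsilon^2/2$, $Z=Z_0^n$ and $M_j(z)=\mathbb P(Z=z\mid\mathcal F_j)$. We look for a time $j$ at which $\mathcal F_j$ predicts $\Gamma_m$ well but predicts $Z$ badly.

**Step 1: good times.** Given $\omega$ and an integer $Q\ge1$, sample $\omega'$ from $\mathbb P_0^\omega$ and then $\omega''$ from $\mathbb P_Q^{\omega'}$. There are $c\in(0,1)$, $Q$ and a set $\Omega_0$ of positive measure such that, for $\omega\in\Omega_0$:

(i) $\mathbb P_0^\omega\{|L\Phi|\ge c\}\ge c$ for every linear map $L:V(\omega)\to\mathbb R^d$ of norm one;

(ii) $\mathbb P_0^\omega\{|\Phi|+\Theta\le1/c\}\ge1/2$;

(iii) the probability that $|\Phi(\omega,\omega'')-\Phi(\omega,\omega')|>c/2$ or $\Theta(\omega,\omega'')>Q$ is at most $cp/4$.

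Indeed, $\int\min(1,|L\Phi|)\,d\mathbb P_0^\omega$ is continuous in $L$ and positive by Lemma 9(a). Compactness gives (i) for small $c$, and (ii) also holds for small $c$. With $c$ fixed, (iii) holds for large $Q$ by martingale convergence, since $\omega''$ has law $\mathbb P_0^\omega$. The choices are uniform on a set of positive measure.

Call $j\ge0$ *good* for $\omega$ if $\sigma^j\omega\in\Omega_0$ and $o_j(\omega)\le c/(4Q)$. Put $R=8\sqrt d/c$.

**Step 2: few good times predict $Z$.** Suppose $j$ is good and $\Delta_j\ge R2^{-n}$. Apply (i) and (iii) at $\sigma^j\omega$, with $L=L_j/\Delta_j$, and shift the samples back by $j$. If the event in (i) occurs and the event in (iii) does not, then Lemma 9(c) gives
$$|x_0''-x_0|\ge c\Delta_j/4>\sqrt d\,2^{-n}.$$
In that case $x_0''$ is outside the cube $z=Z(\omega)$. By Markov's inequality, the conditional probability of the event in (iii), given $\omega'$, exceeds $p/2$ with probability at most $c/2$. Therefore
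$$\mathbb P_j^\omega\{M_{j+Q}(z)\le p/2\}\ge c/2.\tag{8}$$

For a fixed cube $z$, let $J(z)$ count the $j\ge0$ for which both (8) and $M_j(z)\ge p$ hold. At each such time,
$$\mathbb E[(M_{j+Q}(z)-M_j(z))^2\mid\mathcal F_j]\ge cp^2/8 .$$
Orthogonality of martingale increments gives
$$\sum_{j\ge0}\mathbb E(M_{j+Q}(z)-M_j(z))^2\le Q\,\mathbb P(Z=z).$$
Summing over $z$ yields $\mathbb EJ(Z)\le8Q/(cp^2)$. With $q=\lceil8Q/(cp^2\varepsilon)\rceil$, we obtain
$$\mathbb P\{J(Z)\ge q\}\le\varepsilon .\tag{9}$$

**Step 3: most scales have many good times.** Let $\Omega_1$ be the set where at least $q$ of $\sigma^{-1}\omega,\dots,\sigma^{-W}\omega$ lie in $\Omega_0$ and $C_{-1}\cdots C_{-W}\le R'$. Choose $W$, and then $R'$, so large that
$$\int_{\Omega\setminus\Omega_1}(1+\log C_{-1})\,d\mathbb P\le\gamma\varepsilon .$$

Let $j(n)$ be the least $j\ge0$ with $\Delta_j<R2^{-n}$. By Lemma 9(b), $j(n)\to\infty$ and $j(n)\le n/\gamma$ for large $n$. Also, each $j\ge1$ equals $j(n)$ for at most $1+\log C_{j-1}$ values of $n$. By the ergodic theorem, the $n$ with $\sigma^{j(n)}\omega\notin\Omega_1$ have upper density at most $\varepsilon$.

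For all other large $n$, the interval $[j(n)-W,j(n))$ contains at least $q$ good times $j$, and they satisfy
$$R2^{-n}\le\Delta_j\le RR'2^{-n}.\tag{10}$$
Now use (9). Outside events whose probabilities have upper Cesàro mean at most $2\varepsilon$ in $n$, there is a good $j$ satisfying (10) and $M_j(Z)<p$.

**Step 4: this time predicts $\Gamma_m$.** Put $R''=RR'/c$. For such a $j$, condition (ii) and Lemma 9(c) show that $|v_0|\le R''2^{-n}$ with $\mathbb P_j^\omega$-probability at least $1/2$. In that case (5) gives $|v_{-s}|\le K_0R''2^{-n-4\gamma s}$. Hence $\Gamma_m(\omega')=\Gamma_m(\omega)$ for all $m$, unless one of the following occurs:

* $x_0$ is within $R''2^{-n}$ of a level-$(n-k)$ boundary;
* for some $s\ge k$, $x_{-s}$ is within $K_0R''2^{-n-4\gamma s}$ of a level-$n$ boundary.

By (2), the averaged probability of these exceptions is at most
$$\mathbb E\min\Bigl\{1,\ 2dR''\Bigl(2^{-k}+K_0\sum_{s\ge k}2^{-4\gamma s}\Bigr)\Bigr\}.$$
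Choose $k$, independently of $n$, to make this at most $\varepsilon$.

Thus, outside exceptional events that do not depend on $m$ and whose averaged probabilities have upper Cesàro mean at most $3\varepsilon$, some $j\ge0$ satisfies
$$\mathbb P(Z=z,\Gamma_m=g\mid\mathcal F_j)\le\varepsilon^2\,\mathbb P(\Gamma_m=g\mid\mathcal F_j)\tag{11}$$
at the realized values $z,g$.

**Step 5: removing $\mathcal F_j$.** Fix $z$ and $g$, and stop at the first $j$ satisfying (11). This shows that
$$\mathbb P\{Z=z,\ \Gamma_m=g,\ \text{(11) holds for some }j\}\le\varepsilon^2\,\mathbb P(\Gamma_m=g).$$
For each $g$, at most $1/\varepsilon$ cubes $z$ have $\mathbb P(Z=z\mid\Gamma_m=g)>\varepsilon$. Summing over these pairs contributes at most $\varepsilon$. The total is $4\varepsilon$. ∎

## 5. Proof of Theorem A

Fix $t$ and a large integer $b$. For $r=2^{-u}$ we use cubes of level $n=\lceil u\rceil+b$. A ball of radius $r$ meets at most $\nu_b=O(2^{db})$ of them. Fix $\varepsilon<1/\nu_b$, and take $k$ from Proposition 7. Throughout, $n$ is large and $Z_s=Z_s^n$.

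Divide time into blocks $I_i=\{(i-1)\ell+1,\dots,i\ell\}$, and let $Y_i=(Z_s)_{s\in I_i}$. Let $\mathcal R_s$ be the event that $\operatorname{dist}(Z_s,Z_{s'})\le2^{-n/2}$ for some later $s'$ in the same block. By Lemma 3, $\mathbb P(\mathcal R_s)\le\eta_n$, where $\eta_n\to0$ independently of the translation. Put
$$\beta_n=\pi_n(\varepsilon,k)+3\eta_n+\sqrt{\delta_n}+\bigl(2k\sqrt{\delta_n}\bigr)^{1/2}.$$
For each $n$, fix a translation at which $\beta_n$ is at most its average. Propositions 6 and 7 give
$$\limsup_{N\to\infty}\frac1N\sum_{n=k}^N\beta_n\le4\varepsilon.\tag{12}$$

**Step 1: discarding dependent blocks.** Take a large $M$. For $S\subset\{1,\dots,M\}$, consider
$$\sum_{i\in S}H(Y_i)-H((Y_i)_{i\in S}).$$
This quantity is nonnegative, and for the full set it is at most $M\ell\delta_n$. Removing $i$ from $S$ lowers it by the mutual information $I(Y_i;O_i)$, where $O_i=(Y_j)_{j\in S\setminus\{i\}}$.

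Starting from the full set, repeatedly remove an index for which this decrease exceeds $\ell\sqrt{\delta_n}$. After at most $M\sqrt{\delta_n}$ removals, we have
$$I(Y_i;O_i)\le\ell\sqrt{\delta_n}\qquad\text{for every }i\in S.\tag{13}$$

**Step 2: the intensity.** For $s\in I_i$, let $\Gamma^s$ consist of $Z_s^{n-k}$ and the $Z_{s'}$ with $s'\in I_i$ and $s'\le s-k$. Put $q_s(z)=\mathbb P(Z_s=z\mid\Gamma^s)$. Let $N_i(z)$ count the $s\in I_i$ with $Z_s=z$. For $i\in S$, define
$$N_i^*(z)=\sum_{s\in I_i}\mathbf 1\{Z_s=z\}\,\mathbf 1\{q_s(z)\le\varepsilon\}\,\mathbf 1_{\mathcal R_s^c},$$
$$\Lambda_i(z)=\sum_{s\in I_i}q_s(z)\,\mathbf 1\{q_s(z)\le\varepsilon\}\,\mathbf 1_{\mathcal R_s^c}.$$
For $i\notin S$, set both equal to zero. These are functions of $Y_i$, and $\mathbb E\Lambda_i(z)\le\ell\mu(z)$. Define
$$\mathrm{err}_i(z)=\mathbb E|N_i(z)-N_i^*(z)|+\mathbb E\bigl|\mathbb E[N_i^*(z)-\Lambda_i(z)\mid O_i]\bigr| .$$

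Let $i\in S$, and sum over $z$. The first term contributes at most $\ell(\pi_n+\eta_n)$. In the second term, dropping the factors $\mathbf 1_{\mathcal R_s^c}$ costs at most $2\ell\eta_n$. By Pinsker's inequality, what remains is at most
$$\sum_{s\in I_i}\mathbb E\sum_z\bigl|\mathbb P(Z_s=z\mid\Gamma^s,O_i)-q_s(z)\bigr|\le\sum_{s\in I_i}\sqrt{2I(Z_s;O_i\mid\Gamma^s)}.$$
Since $Z_s^{n-k}$ is a function of $Z_s$, the chain rule gives
$$I(Z_s;O_i\mid\Gamma^s)\le\sum_{s-k<s'\le s}I(Z_{s'};O_i\mid Z_{<s'}),$$
where all time indices of $Z$ are restricted to $I_i$. The sum over $s$ is at most $kI(Y_i;O_i)$.

Now apply (13) and Cauchy–Schwarz, and note that each discarded block contributes $\ell$. We find that the measure
$$\rho_M(z)=\frac1{M\ell}\sum_{i\le M}\mathrm{err}_i(z)$$
on the finite set of cubes has total mass at most $\beta_n$. Let $\rho$ be a subsequential limit of $\rho_M$ as $M\to\infty$.

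**Step 3: a single ball.** Let $B=B(y,r)$, with $0<\ell\mu(B)\le1$. Let $\mathcal B$ be the set of cubes $z$ of positive measure with $z\cap X\subset B$, and let $B^-$ be their union. Only the first $m=\lceil t/(\ell\mu(B))\rceil$ blocks affect $G_{y,r}(f)$, and $m\ell\mu(B)\le t+1$.

Among $\lfloor M/m\rfloor$ disjoint windows of $m$ consecutive blocks, one has
$$\sum_i\sum_{z\in\mathcal B}\mathrm{err}_i(z)\le\frac{M\ell\rho_M(\mathcal B)}{\lfloor M/m\rfloor}.$$
The right side tends to $m\ell\rho(\mathcal B)$ along our subsequence. By stationarity we may compute $G_{y,r}$ in this window. Renumber its blocks $1,\dots,m$.

Put $J_i=((i-1)\ell\mu(B),\,i\ell\mu(B)]$. Define $\Lambda$ by spreading the mass $\Lambda_i(z)$ over $J_i\times z$ in proportion to $\mathrm{Leb}\otimes\mu$, for $i\le m$ and $z\in\mathcal B$. Then $\mathbb E\Lambda\le\mathrm{Leb}\otimes\mu_B$.

Given a test function $f$, let $f_i(z)$ be its mean on $J_i\times z$, and put
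$$P_i=\sum_{z\in\mathcal B}f_i(z)N_i^*(z),\qquad W_i=\sum_{z\in\mathcal B}f_i(z)\Lambda_i(z).$$
Thus $\Lambda(f)=\sum_iW_i$.

A time $s$ contributes to these sums only if $\mathcal R_s$ fails and $Z_s^{n-k}$ contains a cube of $\mathcal B$. Two such times in one block would have cubes at distance $O(2^{k-n}+r)\le2^{-n/2}$, so $\mathcal R_s$ would hold for the earlier one. Hence at most one time per block contributes. In particular,
$$0\le P_i\le1,\qquad0\le W_i\le\nu_b\varepsilon\le1 .$$

We make three comparisons. First, discard the visits not counted by $N_i^*$ on $\mathcal B$, and replace $f$ by its means. This gives
$$\Bigl|G_{y,r}(f)-\mathbb E\prod_i(1-P_i)\Bigr|\le m\ell\mu(B\setminus B^-)+\sum_{i,\,z\in\mathcal B}\mathbb E|N_i(z)-N_i^*(z)|+t(t+1)\bigl(\ell\mu(B)+O(2^{-b})\bigr).$$

Second, replace $P_i$ by $W_i$, one factor at a time. The cofactor $\prod_{j<i}(1-P_j)\prod_{j>i}(1-W_j)$ lies in $[0,1]$ and is a function of $O_i$. Therefore
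$$\Bigl|\mathbb E\prod_i(1-P_i)-\mathbb E\prod_i(1-W_i)\Bigr|\le\sum_{i,\,z\in\mathcal B}\mathbb E\bigl|\mathbb E[N_i^*(z)-\Lambda_i(z)\mid O_i]\bigr|.$$

Third,
$$\Bigl|\mathbb E\prod_i(1-W_i)-\mathbb Ee^{-\Lambda(f)}\Bigr|\le\mathbb E\sum_iW_i^2\le(t+1)\nu_b\varepsilon .$$

The measure $\Lambda$ does not depend on $f$. Adding the bounds and letting $M\to\infty$, we obtain
$$\mathrm{Cox}_t(y,r)\le(t+1)\Bigl[\frac{\mu(B\setminus B^-)+\rho(\mathcal B)}{\mu(B)}+\nu_b\varepsilon+t\min(1,\ell\mu(B))+O(t2^{-b})\Bigr].\tag{14}$$
This inequality is trivially true when $\ell\mu(B)>1$.

**Step 4: averaging.** Up to a null set, $B^-$ contains $B(y,(1-O(2^{-b}))r)$. By the second part of Lemma 1,
$$\langle\mu(B\setminus B^-)/\mu(B)\rangle=O(2^{-b}).$$
Place the mass $\rho(z)$ at a point of $z\cap X$. The first part of Lemma 1 and (12) then give $\langle\rho(\mathcal B)/\mu(B)\rangle=O(\varepsilon)$. By Lemma 3, $\ell\mu(B)\to0$ for almost every $y$. Hence
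$$\langle\mathrm{Cox}_t\rangle=O_t(2^{-b}+\nu_b\varepsilon).$$
Let $\varepsilon\to0$ and then $b\to\infty$. ∎

## 6. The Poisson law in Theorem C

Work on the process $\zeta$, and put $w=\lceil n^{3/2}\rceil=o(\ell)$. Approximate $x_s$ within $O(2^{-cw})$ by a fixed function of $\zeta_{s-w},\dots,\zeta_{s+w}$. Let $\tilde Z_s$ be the level-$n$ cube of the approximation. By (2), we can choose translations for which $\mathbb P(\tilde Z_s\ne Z_s)\to0$.

Define $\tilde{\mathcal R}_s$ as before, using $\tilde Z$. Lemma 3 again gives $\mathbb P(\tilde{\mathcal R}_s)\to0$, uniformly in $s$. Discard no blocks, and set
$$N_i^*(z)=\sum_{s\in I_i}\mathbf 1\{\tilde Z_s=z\}\mathbf 1_{\tilde{\mathcal R}_s^c},\qquad\Lambda_i(z)=\ell\mu(z),\qquad O_i=(\zeta_s)_{s\le(i-1)\ell+w}.$$

By (P), the conditional law of the future of $\zeta$, given its past, is almost surely absolutely continuous with respect to the unconditional law. The Cesàro averages of its shifts therefore converge to the unconditional law in total variation. This is the $L^1$ mean ergodic theorem for the transfer operator of the ergodic one-sided shift.

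For all but the first $2w$ times $s\in I_i$, the cube $\tilde Z_s$ depends only on symbols later than $O_i$. By bounded convergence,
$$\sum_z\mathbb E\Bigl|\sum_{s\in I_i}\bigl(\mathbb P(\tilde Z_s=z\mid O_i)-\mathbb P(\tilde Z_s=z)\bigr)\Bigr|=o(\ell).$$
Consequently $\sum_z\mathrm{err}_i(z)=o(\ell)$.

Steps 3 and 4 of Section 5 now apply. The cofactors are functions of $O_i$, because the $W_j$ are deterministic. The bound $W_i\le\ell\mu(B)$ replaces $W_i\le\nu_b\varepsilon$. Finally, $\Lambda(f)$ differs from $(\mathrm{Leb}\otimes\mu_B)(f)$ by at most $t\mu(B\setminus B^-)/\mu(B)$. So $\langle\mathrm{Poi}_t\rangle=O_t(2^{-b})$ for every large $b$. ∎

## 7. Almost sure consequences

**Proof of Theorem B(1).** Take a Lipschitz function $f$ of time alone with $\mathbf 1_{[0,t]}\le f\le\mathbf 1_{[0,t+\eta]}$. For large $t'$, Jensen's inequality gives
$$\mu\{E_r(\cdot,y)>t\}\ge G_{y,r}(f)\ge e^{-t-\eta}-\mathrm{Cox}_{t'}(y,r).\tag{15}$$
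Apply Theorem A and let $\eta\to0$. ∎

**Proof of Theorem B(2).** Fix $t$. By part 1, there are radii $r_i\to0$ such that, for almost every $y$,
$$\liminf_i\mu\{E_{r_i}(\cdot,y)>t\}\ge e^{-t}.$$
So $\limsup_iE_{r_i}(x,y)\ge t$ on a set of $x$ of positive measure.

This upper limit is $T$-invariant almost everywhere. Indeed, $\mu$ has no atoms, and $\tau_B(x)=\tau_B(Tx)+1$ whenever $Tx\notin B$. By ergodicity, the upper limit is at least $t$ almost everywhere. Let $t\to\infty$ through the integers. ∎

Under (P), we can choose the radii so that $\mu\{E_{r_i}(\cdot,y)\le t\}\to1-e^{-t}>0$. The same argument, with $t\to0$, then gives $\liminf E_r=0$.

For return times we use the following selection lemma.

**Lemma 10.** *Let $F\subset X$ be compact with $\mu(F)>0$. There are $D<\infty$ and balls $B_i=B(y_i,r_i)$, with $r_i\to0$ and $\mu(B_i)\to0$, such that*
$$\mu(B(y_i,4r_i))\le D\mu(B(y_i,r_i/8)),\qquad\mu_{B_i}(F)\to1,$$
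*and $\mathrm{Cox}_t(y_i,r_i)\to0$ for every $t$. Under (P), one may also require $\mathrm{Poi}_t(y_i,r_i)\to0$.*

*Proof.* By Lemma 1 and Markov's inequality, for large $D$ the doubling inequality fails on a set of pairs $(y,r)$ of mean less than $\mu(F)/2$. Let $F_r$ be the $r$-neighbourhood of $F$. Lemma 1 also gives
$$\int_F\mu_{B(y,r)}(X\setminus F)\,d\mu(y)=O(\mu(F_r\setminus F))\to0 .$$
Combining these facts with Theorem A, or with Section 6, we can choose suitable $y_i\in F$ and $r_i$ successively. ∎

**Proof of Theorem B(3).** If the claim fails, there are $a,r_0>0$ and a compact set $F$ of positive measure on which $R_r\ge a$ for all $r<r_0$. Take $D$ and $B_i$ from Lemma 10, and put $t=a/(2D)$.

Kac's identity $\mu\{\tau_B=j\}=\mu(B\cap\{\tau_B\ge j\})$ implies
$$\mu\{\tau_B\le m\}\ge m\,\mu(B)\,\mu_B\{\tau_B>m\}.$$
Take $m=\lfloor t/\mu(B_i)\rfloor$ and use (15). This gives
$$\liminf_i\mu_{B_i}\{\tau_{B_i}\le t/\mu(B_i)\}\ge1-\frac{1-e^{-t}}t>0 .$$
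So for large $i$, some $x\in F\cap B_i$ returns to $B_i$ by time $t/\mu(B_i)$. Since $B_i\subset B(x,2r_i)\subset B(y_i,4r_i)$, we get $R_{2r_i}(x)\le tD<a$. This is a contradiction. ∎

**End of the proof of Theorem C.** It remains to show that $\limsup R_r=\infty$. Otherwise $R_r\le a$ for all $r<r_0$ on a compact set $F$ of positive measure. Take $D$ and $B_i$ from Lemma 10.

If $x\in B(y_i,r_i/4)$, then $B(y_i,r_i/4)\subset B(x,r_i/2)\subset B_i$. Hence every $x\in F\cap B(y_i,r_i/4)$ returns to $B_i$ by time $aD/\mu(B_i)$.

Mark each visit to $B_i$ by its distance from $y_i$ divided by $r_i$. Along a subsequence, the marked processes converge in law to a Poisson process on $[0,\infty)\times[0,1]$. Its mark distribution gives $[0,1/8]$ mass at least $1/D$.

Therefore, with probability bounded away from zero, there is exactly one visit to $B_i$ in the rescaled time interval $[0,aD+2]$, and this visit occurs before time $1$ and lies in $B(y_i,r_i/4)$. Such a visit cannot lie in $F$. But the probability of visiting $B_i\setminus F$ before rescaled time $1$ is at most $\mu_{B_i}(X\setminus F)$, which tends to $0$. This is a contradiction. ∎

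## References

[ALP] E. Araujo, Y. Lima, M. Poletti, *Symbolic dynamics for nonuniformly hyperbolic maps with singularities in high dimension*, arXiv:2010.11808.

[B] M. Boshernitzan, *Quantitative recurrence results*, Invent. Math. 113 (1993).

[BS] L. Bunimovich, Y. Su, *Poisson approximations and convergence rates for hyperbolic dynamical systems*, arXiv:2103.05418; *Statistics of weakly chaotic systems*, arXiv:2507.03530.

[CC] J.-R. Chazottes, P. Collet, *Poisson approximation for the number of visits to balls in nonuniformly hyperbolic dynamical systems*, Ergodic Theory Dynam. Systems 33 (2013).

[DF] D. Dragičević, G. Froyland, *Hölder continuity of Oseledets splittings for semi-invertible operator cocycles*, Ergodic Theory Dynam. Systems 38 (2018).

[DL] T. Downarowicz, Y. Lacroix, *The law of series*, Ergodic Theory Dynam. Systems 31 (2011); arXiv:0810.4504.

[FLQ] G. Froyland, S. Lloyd, A. Quas, *Coherent structures and isolated spectrum for Perron–Frobenius cocycles*, Ergodic Theory Dynam. Systems 30 (2010).

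[HKKP] M. Holland, M. Kirsebom, P. Kunde, T. Persson, *Dichotomy results for eventually always hitting time statistics and almost sure growth of extremes*, arXiv:2109.06314.

[HW] N. Haydn, K. Wasilewska, *Limiting distribution and error terms for the number of visits to balls in non-uniformly hyperbolic dynamical systems*, arXiv:1402.2990.

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[M] R. Mañé, *A proof of Pesin's formula*, Ergodic Theory Dynam. Systems 1 (1981).

[OW] D. Ornstein, B. Weiss, *Entropy and data compression schemes*, IEEE Trans. Inform. Theory 39 (1993).

[P] Ł. Pawelec, *Iterated logarithm speed of return times*, Bull. Aust. Math. Soc. 96 (2017).

[PS1] F. Pène, B. Saussol, *Poisson law for some nonuniformly hyperbolic dynamical systems with polynomial rate of mixing*, Ergodic Theory Dynam. Systems 36 (2016).

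[PS2] F. Pène, B. Saussol, *Spatio-temporal Poisson processes for visits to small sets*, arXiv:1803.06865.

[PU] Ł. Pawelec, M. Urbański, *Long hitting times for expanding systems*, arXiv:1812.09231.

[S] O. Sarig, *Bernoulli equilibrium states for surface diffeomorphisms*, J. Mod. Dyn. 5 (2011); arXiv:1107.3711.

[STV] B. Saussol, S. Troubetzkoy, S. Vaienti, *Recurrence, dimensions, and Lyapunov exponents*, J. Stat. Phys. 106 (2002).
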